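\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\dett}{det}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\sdet}{sdet}
\newcommand{\defining}[1]{\textbf{#1}}

\title{Upper bound for ranks of invariant linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

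\begin{document}

\begin{abstract}
We show that every invariant linear series of forms of degree $d$ on generic, symmetric, or skew-symmetric matrices of size at least $(2d)^{1+\epsilon}$ has simultaneous Waring rank at most $(\log 2d)^{O(d/\epsilon)}$ times its dimension. For the series of $d\times d$ minors, earlier decompositions give a factor $d^{(1-o(1))d}$, and our result shows that the Derksen--Teitler lower bound is sharp up to the new factor. A similar bound holds for every isotypic component of the forms on a tensor representation of a product of general linear groups. With no condition on the size of the matrices we obtain the factor $2^{O(d\sqrt{\log d})}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $W$ be a linear series of forms of degree $d$ over $\C$.
Its \defining{simultaneous Waring rank} $r(W)$ is the smallest $r$ for which
\[
  W\subseteq \C\ell_1^d+\dotsb+\C\ell_r^d
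\]
with linear forms $\ell_1,\dotsc,\ell_r$.
When $W$ is spanned by one form $F$, this is the Waring rank $r(F)$.
Clearly $r(W)\geq\dim W$. The ratio $r(W)/\dim W$ can be exponential in $d$:
for instance $r(x_1\dotsm x_d)=2^{d-1}$ by Ranestad and Schreyer \cite{RS}.
See \cite{Landsberg} for background, and \cite{NW} for the role of such decompositions and of partial derivatives in circuit complexity.

Derksen and Teitler \cite{DT} gave a lower bound for $r(W)$ when $W$ is invariant under a connected group.
A basic case is the series $W_d$ spanned by the $d\times d$ minors of a generic $m\times n$ matrix.
Improving on the bound that follows from \cite{RS,Shafiei}, they proved
\begin{equation}\label{eq: DT}
  r(W_d)\geq\sum_{t=0}^d\left(\binom mt\binom nt-\binom{m-1}{t-1}\binom{n-1}{t-1}\right).
\end{equation}
It is natural to ask how close such bounds are to the truth.

The published upper bounds are much larger.
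For the generic determinant $\dett_d$, Derksen \cite{Derksen} showed $r(\dett_d)\leq(5/6)^{\lfloor d/3\rfloor}2^{d-1}d!$,
and Johns and Teitler \cite{JT} showed $r(\dett_d)\leq d\cdot d!$.
Houston, Goucher, and Johnston \cite{HGJ} obtained $2^{d-1}\mathcal B_d$, where $\mathcal B_d$ is the Bell number.
Recently Ju, Choi, and Kim \cite{JCK} lowered this to $2^{d-1}(\mathcal B_d-2^{d-1}+d+1)$.
Applied to one minor at a time, each of these bounds $r(W_d)/\dim W_d$ by a quantity of size $d^{(1-o(1))d}$.

We replace the base $d^{1-o(1)}$ by a power of $\log d$ once the matrix is somewhat larger than the degree,
and we do so for all invariant series. Logarithms are to base $2$, and implied constants are absolute.
Here is the case of matrices.

\begin{theorem}\label{thm: matrices}
Let $Y=\C^m\otimes\C^n$ and $G=\SL_m\times\SL_n$, or let $Y$ be $S^2\C^n$ or $\Lambda^2\C^n$, with $G=\SL_n$ and $m=n$.
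Let $d\geq2$ and let $W\subseteq S^dY$ be any $G$-invariant subspace.
\begin{enumerate}
\item If $0<\epsilon\leq1$ and $m,n\geq(2d)^{1+\epsilon}$, then
\[
  \dim W\leq r(W)\leq(\log 2d)^{O(d/\epsilon)}\dim W .
\]
\item For all $m$ and $n$, we have $r(W)\leq 2^{O(d\sqrt{\log d})}\dim W$.
\end{enumerate}
\end{theorem}

In particular, \eqref{eq: DT} is sharp up to a factor $(\log 2d)^{O(d/\epsilon)}$ in the first range.
The main theorem, Theorem~\ref{thm: main}, has explicit constants and applies to sums of isotypic components for any tensor representation.
It rests on a statement about exterior powers, Theorem~\ref{thm: exterior}:
if $N\geq k^{1+\epsilon}$, then the space of alternating $k$-tensors on $\C^N$ lies in the span of
$(\log 2k)^{O(k/\epsilon)}\binom Nk$ decomposable tensors. The usual expansion uses $k!\binom Nk$.

The idea is as follows.
Regard an alternating tensor as a polynomial function of $k$ points in an affine space.
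Multiplying by a fixed alternating polynomial makes it symmetric, and the symmetric tensors have a basis of decomposable tensors.
The multiplication can then be undone by a residue, which is a sum of comparatively few tensor products of linear maps.

We do not determine whether the factor in Theorem~\ref{thm: matrices} can be lowered to $2^{O(d)}$.
Remark~\ref{rem: limit} shows that our basic construction cannot achieve this.
Also, the determinant itself is covered by part (2) only.

Section~\ref{section: preparation} collects notation and preliminary lemmas.
The theorems are proved in Section~\ref{section: main results}, and Section~\ref{section: examples} works out some special cases.

\section{Preparation}\label{section: preparation}

All vector spaces are finite-dimensional over $\C$, apart from polynomial rings and modules over them.

\subsection{Simultaneous tensor rank}

For a subspace $L\subseteq V_1\otimes\dotsb\otimes V_k$, let $R(L)$ be the least number of
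\defining{decomposable tensors} $v_1\otimes\dotsb\otimes v_k$ whose span contains $L$.
We use the following facts freely.
The number $R(L)$ does not increase when we pass to a subspace, permute the factors,
or apply a map $\phi_1\otimes\dotsb\otimes\phi_k$. Moreover
\[
  R(L+L')\leq R(L)+R(L'),\qquad R(L\otimes L')\leq R(L)R(L'),
\]
where in the second inequality the factors of $L$ and $L'$ are kept separate.

Inside $V^{\otimes k}$ we write $S^kV$ and $\Lambda^kV$ for the symmetric and the alternating tensors.
The tensors $v^{\otimes k}$ span $S^kV$, so
\begin{equation}\label{eq: sym}
  R(S^kV)=\dim S^kV .
\end{equation}

\begin{notation}
For integers $h\geq2$ and $N\geq1$, let $Q(h,N)$ be the least real number $Q\geq1$ such that
\[
  R(\Lambda^k\C^N)\leq Q^k\binom Nk\qquad\text{for all }1\leq k\leq h .
\]
\end{notation}

We pass from tensors to forms by the polarization identity
\begin{equation}\label{eq: polarization}
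  \ell_1\dotsm\ell_d=\frac1{2^{d-1}d!}\sum_{\eta_2,\dotsc,\eta_d=\pm1}\eta_2\dotsm\eta_d\,(\ell_1+\eta_2\ell_2+\dotsb+\eta_d\ell_d)^d .
\end{equation}

\subsection{Schur modules}

Let $\lambda$ be a partition of $k$ with at most $\dim V$ rows, and let $S_\lambda V$ be the corresponding irreducible $\GL(V)$-module.
By Schur--Weyl duality, the isotypic component of type $S_\lambda V$ in $V^{\otimes k}$ is irreducible under $\GL(V)\times\fS_k$; see \cite[Lecture~6]{FH}.

Let $\delta$ be the number of boxes on the diagonal of $\lambda$, let $\lambda'$ be the conjugate partition, and put
\[
  \alpha_i=\lambda_i-i,\qquad\beta_i=\lambda'_i-i+1\qquad(1\leq i\leq\delta).
\]
Thus $\alpha_i\geq0$ counts the boxes to the right of the $i$th diagonal box, and $\beta_i\geq1$ counts that box and those below it.
Both sequences are strictly decreasing, and $\sum_i(\alpha_i+\beta_i)=k$. Define
\[
  L_\lambda(V)=\bigotimes_{i=1}^\delta\left(\Lambda^{\beta_i}V\otimes S^{\alpha_i}V\right)\subseteq V^{\otimes k}.
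\]

\begin{lemma}\label{lemma: hooks}
The module $L_\lambda(V)$ contains a copy of $S_\lambda V$, and
$\dim L_\lambda(V)\leq e^{3k}\dim S_\lambda V$.
\end{lemma}

\begin{proof}
Build the diagram of $\lambda$ by adding the first column, then the rest of the first row,
then the rest of the second column, and so on.
Every intermediate shape is a partition. The steps are alternately a vertical strip of size $\beta_i$ and a horizontal strip of size $\alpha_i$.
Pieri's rules give the first statement.

Let $N=\dim V$. By the hook-content formula, the Schur module of the hook $(\alpha+1,1^{\beta-1})$ has dimension
$\frac{\beta}{\alpha+\beta}\binom{N+\alpha}{\alpha}\binom N\beta$.
Giambelli's formula expresses the character of $S_\lambda V$ as a determinant of hook characters
(see \cite[I.3, Examples 4 and 9]{Macdonald} for both formulas). Hence
\[
  \dim S_\lambda V=\Delta\prod_{i=1}^\delta\beta_i\binom{N+\alpha_i}{\alpha_i}\binom N{\beta_i},
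\]
where $\Delta$ is the Cauchy determinant
\[
  \Delta=\det\left(\frac1{\alpha_i+\beta_j}\right)
  =\frac{\prod_{i<j}(\alpha_i-\alpha_j)(\beta_i-\beta_j)}{\prod_{i,j}(\alpha_i+\beta_j)}>0 .
\]
It follows that $\dim S_\lambda V\geq\Delta\dim L_\lambda(V)$.

The $\delta^2$ factors in the denominator of $\Delta$ have average $y=k/\delta$, so their product is at most $y^{\delta^2}$.
For $i<j$, both $\alpha_i-\alpha_j$ and $\beta_i-\beta_j$ are at least $j-i$.
Using $y^i/i!\leq e^y$ and $y\leq e^y$, we get
\[
  \frac1\Delta\leq\prod_{i=0}^{\delta-1}\frac{y^{2i+1}}{(i!)^2}\leq e^{3y\delta}=e^{3k}. \qedhere
\]
\end{proof}

\subsection{A residue lemma}

Let $U$ be a vector space and $x=(x_1,\dotsc,x_k)$.
For a $k\times k$ array $\Theta=(\Theta_{ab})$ with entries in $\End(U)\otimes\C[x]$, put
\[
  \Det\Theta=\sum_{\sigma\in\fS_k}\sgn(\sigma)\,\Theta_{1\sigma(1)}\otimes\dotsb\otimes\Theta_{k\sigma(k)}
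  \in\End(U^{\otimes k})\otimes\C[x].
\]
This is multilinear in the rows of $\Theta$.
When $\dim U=1$, the next lemma is a case of the transformation law for residues \cite[Chapter~5]{GH}.
It is also close in spirit to Good's proof of MacMahon's master theorem \cite{Good}.

\begin{lemma}\label{lemma: residue}
Let $M\geq1$, and suppose that $\sum_b\Theta_{ab}x_b=x_a^M\,\Id_U$ for every $a$.
Then the coefficient of $(x_1\dotsm x_k)^{M-1}$ in $\Det\Theta$ is the identity of $U^{\otimes k}$.
\end{lemma}

\begin{proof}
Put $K_{aa}=\Theta_{aa}-x_a^{M-1}\Id_U$, and $K_{ab}=\Theta_{ab}$ for $a\neq b$.
Then $\sum_bK_{ab}x_b=0$ for every $a$. Multilinearity gives
\[
  \Det\Theta=\sum_{I\subseteq\{1,\dotsc,k\}}\Bigl(\prod_{a\notin I}x_a^{M-1}\Bigr)\Det K_I .
\]
Here $K_I=(K_{ab})_{a,b\in I}$, and $\Det K_I$ acts on the factors indexed by $I$ and as the identity on the others.
The term $I=\emptyset$ contributes the identity to the required coefficient.

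For $I\neq\emptyset$, the contribution is the coefficient of $\prod_{a\in I}x_a^{M-1}$ in $\Det K_I$.
It is unchanged if we set $x_b=0$ for all $b\notin I$.
After this substitution, $\sum_{b\in I}K_{ab}x_b=0$.
Choose arbitrary linear functionals $\phi_a$ on $\End(U)$ for $a\in I$.
Applying $\bigotimes_{a\in I}\phi_a$ to $\Det K_I$ gives the ordinary determinant of $(\phi_a(K_{ab}))_{a,b\in I}$.
This matrix has entries in an integral domain and kills the nonzero vector $(x_b)_{b\in I}$, so its determinant is zero.
Therefore $\Det K_I$ vanishes after the substitution, and the contribution is zero.
\end{proof}

\section{Main Results}\label{section: main results}

We first treat exterior powers. The following proposition reduces the problem to finding a pencil of linear maps with left inverses of low degree.

\begin{prop}\label{prop: pencil}
Let $A_1,\dotsc,A_k:U\to Z$ be linear maps, let $A(x)=\sum_bx_bA_b$, and let $M\geq1$.
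Suppose that for each $a$ there is a family of linear maps $P_a(x):Z\to U$,
polynomial and homogeneous of degree $M-1$ in $x$, such that
\begin{equation}\label{eq: left inverse}
  P_a(x)A(x)=x_a^M\,\Id_U .
\end{equation}
Then
\[
  R(\Lambda^kU)\leq M^k\binom{\dim Z+k-1}{k}.
\]
\end{prop}

\begin{proof}
Let $T\in\Lambda^kU$ and put
\[
  F=\sum_{\sigma\in\fS_k}\sgn(\sigma)\,(A_{\sigma(1)}\otimes\dotsb\otimes A_{\sigma(k)})\,T\in Z^{\otimes k}.
\]
Exchanging two tensor factors produces one sign from $T$ and another from reindexing the sum. So $F\in S^kZ$.

Put $P(x)=P_1(x)\otimes\dotsb\otimes P_k(x)$ and $\Theta_{ab}=P_a(x)A_b$.
Then $P(x)F=(\Det\Theta)\,T$.
By \eqref{eq: left inverse} and Lemma~\ref{lemma: residue}, the coefficient of $(x_1\dotsm x_k)^{M-1}$ in $P(x)F$ is $T$.

The polynomial $P(x)F$ is homogeneous of degree $k(M-1)$.
The only monomial of this degree with all exponents congruent to $-1$ modulo $M$ is $(x_1\dotsm x_k)^{M-1}$.
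Hence, with $\mu_M$ the group of $M$th roots of unity,
\[
  T=\frac1{M^k}\sum_{\zeta\in\mu_M^k}\zeta_1\dotsm\zeta_k\,P(\zeta)F .
\]
Thus $\Lambda^kU\subseteq\sum_\zeta P(\zeta)(S^kZ)$.
Each $P(\zeta)$ is a tensor product of linear maps, so the claim follows from \eqref{eq: sym}.
\end{proof}

Multiplication of polynomials in several variables supplies suitable pencils.

\begin{lemma}\label{lemma: polynomials}
Let $1\leq k\leq N$, and let $j,f,g$ be positive integers with $f^j\geq k$. Put
\[
  D=\lceil N/g^j\rceil\,(f+g-1)^j .
\]
Then
\[
  R(\Lambda^k\C^N)\leq\left(\frac{2e\,jg\,D}{N}\right)^k\binom Nk .
\]
\end{lemma}

\begin{proof}
In $\C[z]=\C[z_1,\dotsc,z_j]$, let $U$ be the space of polynomials of degree less than $g$ in each variable,
and let $Z$ be the space of those of degree less than $f+g-1$ in each variable.
Choose distinct points $\xi_1,\dotsc,\xi_k\in\{0,\dotsc,f-1\}^j$.
Lagrange interpolation on this grid gives polynomials $w_1,\dotsc,w_k$, of degree less than $f$ in each variable,
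with $w_a(\xi_a)=1$ and $w_b(\xi_a)=0$ for $b\neq a$.
Let $A_b:U\to Z$ be multiplication by $w_b$.

Put $M=j(g-1)+1$, and let $\fm_a\subseteq\C[z]$ be the maximal ideal of $\xi_a$.
Elements of $U$ have total degree less than $M$, so $U\to\C[z]/\fm_a^M$ is injective.
Let $\rho_a:\C[z]/\fm_a^M\to U$ be a linear left inverse.
We can write
\[
  \sum_bx_bw_b=x_a-\nu_a(x),
\]
where $\nu_a(x)$ is linear in $x$ with coefficients in $\fm_a$. For $v\in Z$ define
\[
  P_a(x)v=\rho_a\Bigl(v\sum_{i=0}^{M-1}x_a^{M-1-i}\nu_a(x)^i\Bigr).
\]
This is homogeneous of degree $M-1$ in $x$, and for $u\in U$ we have
\[
  P_a(x)A(x)u=\rho_a\bigl(u\,(x_a^M-\nu_a(x)^M)\bigr)=x_a^Mu .
\]
So \eqref{eq: left inverse} holds.

It still holds after tensoring $U$ and $Z$ with $\C^t$, and all the maps with the identity, where $t=\lceil N/g^j\rceil$.
The space $U\otimes\C^t$ surjects onto $\C^N$, and $\dim(Z\otimes\C^t)=D$.
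Proposition~\ref{prop: pencil} now gives $R(\Lambda^k\C^N)\leq M^k\binom{D+k-1}{k}$.
Finally $M\leq jg$, and since $D\geq N\geq k$,
\[
  \binom{D+k-1}k\leq\left(\frac{2eD}k\right)^k\leq\left(\frac{2eD}N\right)^k\binom Nk . \qedhere
\]
\end{proof}

Using more variables lowers the degree $M$ but enlarges $Z$ relative to $U$.
The same balance appears in Behrend's construction of sets without arithmetic progressions \cite{Behrend}
and in constructions of graphs made of large induced matchings \cite{FLNRRS,AMS}, which suggested the choices below.

\begin{theorem}\label{thm: exterior}
Let $h\geq2$.
\begin{enumerate}
\item If $0<\epsilon\leq1$ and $N\geq h^{1+\epsilon}$, then $Q(h,N)\leq15\,(2\lceil\log h\rceil)^{2+2/\epsilon}$.
\item For every $N$, we have $Q(h,N)\leq2^{4\sqrt{\log h}+7}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The cases $k=1$ and $k>N$ in the definition of $Q(h,N)$ are trivial. So let $2\leq k\leq\min(h,N)$.
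In both parts we choose $j$ and $g$, put $f=\lceil k^{1/j}\rceil\leq2k^{1/j}$,
and estimate the number $q=2e\,jg\,D/N$ from Lemma~\ref{lemma: polynomials}.

(1) Put
\[
  l=\lceil\log k\rceil,\qquad y=\frac{\epsilon\log k}{\log(2l)},\qquad j=\max(1,\lfloor y\rfloor),\qquad g=jf .
\]
Then $y/2\leq j\leq l$, so $f\leq2k^{2/y}=2(2l)^{2/\epsilon}$.
We claim that $g^j\leq N$. If $j=1$, then $g=k\leq N$. Otherwise $j\leq y$, and
\[
  g^j\leq(2j)^jk\leq(2l)^yk=k^{1+\epsilon}\leq N .
\]
Consequently $\lceil N/g^j\rceil g^j\leq2N$, and $D\leq2N(1+1/j)^j\leq2eN$. Therefore
\[
  q\leq4e^2j^2f\leq2e^2(2l)^{2+2/\epsilon}\leq15\,(2l)^{2+2/\epsilon}.
\]

(2) Put $j=\lceil\sqrt{\log k}\,\rceil$ and $g=f$.
Since $k^{1/j}\leq2^j$, we have $g\leq2^j$. Also $g^j\leq2^jk\leq2^jN$. Hence
$D\leq2^j(N+g^j)\leq2^{2j+1}N$. Using $j\leq2^{j-1}$, we get
\[
  q\leq4e\,j\,2^{3j}\leq2^{4j+3}\leq2^{4\sqrt{\log k}+7}.
\]

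Both estimates are nondecreasing in $k$, which completes the proof.
\end{proof}

We can now prove the main theorem.
A representation has many embeddings in a tensor power, and we control the rank of only one of them and of its images under permutations.
These are enough to span a whole isotypic component.

\begin{theorem}\label{thm: main}
Let $G=\GL(V_1)\times\dotsb\times\GL(V_s)$, and let $Y$ be a quotient representation of
$V_1^{\otimes p_1}\otimes\dotsb\otimes V_s^{\otimes p_s}$, where each $p_i\geq1$. Put $p=\sum_ip_i$.
Let $d\geq1$ and let $W\subseteq S^dY$ be a sum of isotypic components of $S^dY$.
Let $h\geq2$ bound the number of rows of every $\lambda^i$ in every constituent
$S_{\lambda^1}V_1\otimes\dotsb\otimes S_{\lambda^s}V_s$ of $W$, and put $Q=\max_iQ(h,\dim V_i)$. Then
\[
  \dim W\leq r(W)\leq2^{d-1}(e^3Q)^{pd}\dim W .
\]
In particular, $r(W)\leq(\log 2h)^{O(pd/\epsilon)}\dim W$ if $0<\epsilon\leq1$ and $\dim V_i\geq h^{1+\epsilon}$ for all $i$.
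In all cases, $r(W)\leq2^{O(pd\sqrt{\log h})}\dim W$.
\end{theorem}

Since $\lambda^i$ is a partition of $p_id$, one may always take $h=\max(2,pd)$.

\begin{proof}
The lower bound is clear. Simultaneous Waring rank is subadditive,
so we may assume that $W$ is a single isotypic component, of type $S=\bigotimes_iS_{\lambda^i}V_i$.

Let $E=\bigotimes_iV_i^{\otimes p_id}$.
Regrouping the factors into $d$ blocks and multiplying gives $G$-equivariant surjections
\[
  E\longrightarrow Y^{\otimes d}\longrightarrow S^dY .
\]
Call the composite $\pi$. It sends each decomposable tensor in $E$ to a product of $d$ elements of $Y$,
that is, to a product of $d$ linear forms.

Let $L=\bigotimes_iL_{\lambda^i}(V_i)\subseteq E$.
This is a tensor product of symmetric and exterior powers whose degrees add up to $pd$.
The exterior powers have degree at most $h$.
By \eqref{eq: sym}, the definition of $Q$, and Lemma~\ref{lemma: hooks},
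\[
  R(L)\leq Q^{pd}\dim L\leq(e^3Q)^{pd}\dim S .
\]
The same lemma shows that $L$ contains a submodule $S_0\cong S$.

The group $\Gamma=\prod_i\fS_{p_id}$ acts on $E$ by permuting factors.
This action commutes with $G$ and preserves decomposable tensors.
So \eqref{eq: polarization} gives
\begin{equation}\label{eq: one copy}
  r\bigl(\pi(\gamma S_0)\bigr)\leq2^{d-1}(e^3Q)^{pd}\dim S\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

By Schur--Weyl duality, the isotypic component of type $S$ in $E$ is irreducible under $G\times\Gamma$.
It therefore equals $\sum_\gamma\gamma S_0$.
By complete reducibility its image under $\pi$ is $W$, so $W=\sum_\gamma\pi(\gamma S_0)$.
Each summand is zero or isomorphic to the irreducible module $S$.
Hence $W$ is the direct sum of $\dim W/\dim S$ of them.
Adding the corresponding inequalities \eqref{eq: one copy} proves the upper bound.
The last two assertions follow from Theorem~\ref{thm: exterior}.
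\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: matrices}]
The module $S^d(\C^m\otimes\C^n)$ is the direct sum of the $S_\lambda\C^m\otimes S_\lambda\C^n$ over partitions $\lambda$ of $d$.
The modules $S^d(S^2\C^n)$ and $S^d(\Lambda^2\C^n)$ are the direct sums of the $S_\lambda\C^n$
over partitions of $2d$ with even rows and with even columns, respectively \cite[\textsection2.3]{Weyman}.
Nonzero Schur modules for distinct partitions of the same size are irreducible and non-isomorphic for the special linear group.
So every $G$-invariant subspace is a sum of isotypic components for the general linear groups.
Apply Theorem~\ref{thm: main} with $p=2$ and $h=2d$.
\end{proof}

\begin{remark}\label{rem: limit}
No choice of pencil in Proposition~\ref{prop: pencil} can remove the logarithm.
This follows from a count in the style of Golod and Shafarevich \cite{GS}.
Suppose that \eqref{eq: left inverse} holds with $U\neq0$, and let $c=\dim Z/\dim U\geq1$.
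The image of the transposed map $Z^*\otimes\C[x](-1)\to U^*\otimes\C[x]$ contains $U^*\otimes(x_1^M,\dotsc,x_k^M)$.
Comparing Hilbert series at $0<t<1$ gives
\[
  ct\geq1-(1-t^M)^k .
\]
At $t=1/(2c)$ this yields $e^{-kt^M}\geq1/2$, so $k\leq(2c)^M$ and $Mc\geq\frac12\log k$.
The bound in Proposition~\ref{prop: pencil} is at least $(Mc)^k\dim\Lambda^kU$,
hence at least $(\frac12\log k)^k\dim\Lambda^kU$.
This limits the construction only. It is not a lower bound for the rank.
\end{remark}

\section{Examples}\label{section: examples}

Throughout this section $0<\epsilon\leq1$.

\begin{example}\label{ex: minors}
Let $W_d$ be spanned by the $d\times d$ minors of the generic $m\times n$ matrix $(x_{i,j})$, where $2\leq d\leq m\leq n$.
For this series a condition on $n$ alone is enough.
Fix rows $i_1<\dotsb<i_d$, and consider the linear map on $(\C^n)^{\otimes d}$ that sends the basis tensor
with indices $j_1,\dotsc,j_d$ to $x_{i_1,j_1}\dotsm x_{i_d,j_d}$.
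It takes decomposable tensors to products of linear forms,
and it takes $\Lambda^d\C^n$ onto the span of the minors in the chosen rows.
Summing over the choices of rows and using \eqref{eq: polarization}, we get
\begin{equation}\label{eq: minors}
  \binom md\binom nd\leq r(W_d)\leq2^{d-1}Q(d,n)^d\binom md\binom nd .
\end{equation}
If $n\geq d^{1+\epsilon}$, then
\[
  r(W_d)\leq\left(30\,(2\lceil\log d\rceil)^{2+2/\epsilon}\right)^d\binom md\binom nd .
\]
This includes the maximal minors, $m=d$.
The right side of \eqref{eq: DT} is at least $\binom md\binom nd$,
because the negative part of each term is at most the positive part of the preceding term.
So \eqref{eq: DT} is sharp up to the same factor.

Table~\ref{table: minors} compares the bounds for fixed $\epsilon$.
The comparison is asymptotic, and the earlier bounds are better for small $d$.

\begin{table}[htb]
\begin{tabular}{ll}
\toprule
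Source & Bound for $(r(W_d)/\dim W_d)^{1/d}$\\
\midrule
Derksen; Johns--Teitler & $O(d)$\\
Houston--Goucher--Johnston; Ju--Choi--Kim & $O(d/\log d)$\\
\midrule
Theorem~\ref{thm: exterior}, all $n$ & $O(2^{4\sqrt{\log d}})$\\
Theorem~\ref{thm: exterior}, $n\geq d^{1+\epsilon}$ & $O((\log d)^{2+2/\epsilon})$\\
\bottomrule
\end{tabular}
\caption{Upper bounds for the series of minors. The constant in the last row depends on $\epsilon$.}\label{table: minors}
\end{table}
\end{example}

\begin{example}
Let $W$ be spanned by the Pfaffians of the principal $2d\times2d$ submatrices of a generic $n\times n$ skew-symmetric matrix, with $d\geq2$.
This is the component $\Lambda^{2d}\C^n$ of $S^d(\Lambda^2\C^n)$.
If $n\geq(2d)^{1+\epsilon}$, then Theorem~\ref{thm: matrices} gives
\[
  \binom n{2d}\leq r(W)\leq(\log 2d)^{O(d/\epsilon)}\binom n{2d}.
\]
In the same range, the rank is within the same factor of the dimension for the $d\times d$ minors of a generic symmetric matrix.
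This is also true for the degree $d$ part of any invariant ideal in the three cases of Theorem~\ref{thm: matrices},
such as a power or a symbolic power of a determinantal or Pfaffian ideal.
\end{example}

\begin{example}
Let $k\geq2$ and $k^{1+\epsilon}\leq N\leq2^k$.
By Theorem~\ref{thm: exterior}, every tensor in $\Lambda^k\C^N$ has tensor rank at most $(\log 2k)^{O(k/\epsilon)}\binom Nk$.
The tensors of rank at most $r$ form a constructible set of dimension at most $rkN$.
So a general alternating tensor has rank at least $\binom Nk/(kN)\geq4^{-k}\binom Nk$.
This determines both the general and the maximal tensor rank of alternating tensors up to a factor $(\log 2k)^{O(k/\epsilon)}$.
\end{example}

\begin{example}
Finally take $d=m=n$ in \eqref{eq: minors}.
Part (2) of Theorem~\ref{thm: exterior}, together with the lower bound from \cite{DT}, gives
\[
  \binom{2n}n-\binom{2n-2}{n-1}\leq r(\dett_n)\leq2^{4n\sqrt{\log n}+8n}.
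\]
By Theorem~\ref{thm: matrices}(2), the Pfaffian $\pf_n$ of a generic $2n\times2n$ skew-symmetric matrix
and the determinant $\sdet_n$ of a generic symmetric matrix also have Waring rank $2^{O(n\sqrt{\log n})}$.
The lower bound for $\dett_n$ shows that a factor exponential in $d$ is unavoidable in Theorem~\ref{thm: matrices}(2).
We do not know whether an exponential factor suffices.
\end{example}

\end{document}
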